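\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\fr}{\mathfrak}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Comparison for arbitrary parabolic subalgebras]{Casselman's comparison theorem for arbitrary parabolic subalgebras}
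\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a Casselman-Wallach representation $V$ of a real linear reductive group $G$ and the nilradical $\fr u$ of an arbitrary, not necessarily real, parabolic subalgebra $\fr q$ of the complexified Lie algebra. We prove that the spaces $H_j(\fr u,V)$ are Hausdorff and compute them from the Harish-Chandra module $V_K$. If $\fr q$ has a Levi factor stable under complex conjugation and the Cartan involution $\theta$, then $H_j(\fr u,V)$ is the smooth globalization of $H_j(\fr u,V_K)$. The $\theta$-stable case gives Vogan's conjecture for the smooth and the distribution globalizations. In general, after conjugating $\fr q$ by $G$, the space $H_j(\fr u,V)$ is the direct product of the smooth globalizations of the weight spaces of a circle group in $H_j(\fr u,V_K)$. It follows that all the subspaces $\fr u^kV$ are closed.
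\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A Harish-Chandra module $W$ of a real linear reductive group $G$ can be completed to a representation of $G$ in four canonical ways. These are the minimal and maximal globalizations $W_{\min}$ and $W_{\max}$ (\cite{Schmid}), the smooth globalization $W_\infty$, and the distribution globalization $W_{-\infty}$. A comparison theorem says that one of these completions commutes with the homology of the nilradical of a parabolic subalgebra.

Our subject is $W_\infty$. Fix a Cartan involution $\theta$ and put $K=G^\theta$. By a \emph{Harish-Chandra module} we mean an admissible finitely generated $(\fr g,K)$-module. A \emph{Casselman-Wallach representation} is a smooth Fr\'echet representation $V$ of moderate growth whose space $V_K$ of $K$-finite vectors is a Harish-Chandra module. Such a $V$ is nuclear, and $V\mapsto V_K$ is an equivalence between the two categories, with inverse $W\mapsto W_\infty$ (\cite{Casselman}, \cite[Chapter 11]{Wallach}, \cite{BK}). For the nilradical $\fr n$ of a minimal real parabolic subalgebra, Casselman's comparison theorem states that $H_j(\fr n,V_K)\cong H_j(\fr n,V)$. Proofs were published by Hecht and Taylor (\cite{HT3}) and by Li, Liu and Yu (\cite{LLY}).

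Here we extend this theorem to every parabolic subalgebra $\fr q$ of the complex Lie algebra $\fr g$ (Theorem \ref{T:main}). Let $\fr u$ be the nilradical of $\fr q$, and call a subalgebra \emph{stable} if it is preserved by both $\theta$ and complex conjugation. We prove that $H_j(\fr u,V)$ is always Hausdorff. If $\fr q$ has a stable Levi factor $\fr l$, with corresponding subgroup $L\subset G$, then $V_K\subset V$ induces isomorphisms of Fr\'echet representations of $L$,
\begin{equation}\label{E:intro1}
H_j(\fr u,V_K)_\infty\cong H_j(\fr u,V),\quad j\geq0.
\end{equation}
A general $\fr q$ is not $G$-conjugate to one with a stable Levi factor. After conjugation it does have a Levi factor $\fr r$ containing a stable Cartan subalgebra. The group $L$ attached to $\fr l=\fr r\cap\bar{\fr r}$ then has a central circle, whose weight spaces we denote by $[n]$, such that
\begin{equation}\label{E:intro2}
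\prod_{n\gg-\infty}\bigl(H_j(\fr u,V_K)[n]\bigr)_\infty\cong H_j(\fr u,V),\quad j\geq0.
\end{equation}
We deduce that $\fr u^kV$ is closed for all $\fr q$ and $k$, and we identify $V/\fr u^kV$ (Theorem \ref{T:closed}).

The proof rests on a vanishing result for complexes (Theorem \ref{T:vanishing}). It implies that a complex of nuclear smooth representations of moderate growth is exact if its homology is finite under the center of $\cU(\fr g)$ and its $\fr n$-homology is zero. The homology is not assumed to be Hausdorff, which is what makes the result a source of closed range theorems. To prove it we carry the vanishing from $\fr n$ to the nilradicals of all Borel subalgebras, one simple root at a time, and then recover the complex from a Dolbeault complex on the flag variety. Complex roots are handled by a homological form of Liouville's theorem (\S\ref{S:complex}), and noncompact imaginary roots by a computation on the upper half plane (\S\ref{S:flag}).

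In \S\ref{S:Schwartz} we apply the vanishing result to projective resolutions tensored with the Schwartz space of the group. Together with the theorem for minimal parabolic subalgebras, which we use as an input, this reduces \eqref{E:intro1} to the case of a Borel subalgebra. That case is settled in \S\ref{S:main} by a second induction along simple roots. The Liouville argument then leads from \eqref{E:intro1} to \eqref{E:intro2}.

The closest earlier results concern real $\fr q$. Casselman's own work on that case is unpublished. Bunke and Olbrich derived it from theorems announced by Kashiwara and Schmid (\cite{BO}, \cite{KS}). Recently Xiao and Yu (\cite{XY}) proved \eqref{E:intro1} and the closedness of $\fr u^kV$ for all real $\fr q$, using Bruhat filtrations and \cite{CWYZ}; they also report a different proof by Xue. We do not use these results, and we obtain the real case again as a special case. For $W_{\min}$, the analogue of \eqref{E:intro1} is due to Hecht and Taylor for Borel subalgebras (\cite{HT2}) and to Bratten in general (\cite{Bratten}). Whether it holds for $W_\infty$ is asked in \cite[\S6]{Bratten2}. For $\theta$-stable $\fr q$, Vogan conjectured it for all four globalizations (\cite[Conjecture 10.3]{Vogan}). This is known for $W_{\min}$ and $W_{\max}$ (\cite{Bratten}, \cite{BC}); see \cite{JSY} for a related Hausdorffness theorem for compact groups. To our knowledge the cases of $W_\infty$ and $W_{-\infty}$ were open, and Corollary \ref{C:Vogan} settles both. All the comparison theorems just listed assume a stable Levi factor.

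\smallskip
\noindent\textbf{Notation and conventions.} Throughout, $G$ is an open subgroup of $\mathbf G(\RR)$, where $\mathbf G$ is a connected reductive algebraic group over $\RR$. Real Lie algebras carry a subscript $0$, which is dropped for their complexifications. A bar denotes conjugation with respect to $\fr g_0$, and $\cZ(\fr g)$ is the center of $\cU(\fr g)$. We put $\ii=\sqrt{-1}$ and $\NN=\{0,1,2,\dots\}$.

Complexes are chain complexes which vanish in all sufficiently negative degrees. Homology means cycles modulo boundaries, with no closure taken. An \emph{NF space} is a nuclear Fr\'echet space. The completed tensor product with an NF space preserves exact sequences of NF spaces (\cite[Appendix A]{CHM}). For a Nash manifold $Y$ and an NF space $E$, the space of $E$-valued Schwartz functions is $\cS(Y,E)=\cS(Y)\hot E$. An \emph{SF complex} is a complex of smooth moderate growth representations on NF spaces, with continuous equivariant differentials.

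\section{Koszul complexes and parabolic subalgebras}\label{S:prelim}

This section collects known algebraic and structural facts in the form in which we need them.

For a complex $C$ of modules over a Lie algebra $\fr v$, let $\Lambda(\fr v,C)$ be the total Koszul complex $\bigwedge\fr v\otimes C$, and let $H_j(\fr v,C)$ be its homology. There is a convergent spectral sequence $H_p(\fr v,H_q(C))\Rightarrow H_{p+q}(\fr v,C)$, so $\Lambda(\fr v,\cdot)$ preserves quasi-isomorphisms. If $s_Y$ is exterior multiplication by $Y\in\fr v$, then $Y$ acts on $\Lambda(\fr v,C)$ by
\begin{equation}\label{E:homotopy}
Y=ds_Y+s_Yd.
\end{equation}
For a semidirect product we have
\begin{equation}\label{E:stages}
\Lambda(\fr v_1\ltimes\fr v_2,C)=\Lambda(\fr v_1,\Lambda(\fr v_2,C)).
\end{equation}
For a one-dimensional algebra $\CC e$, the complex $\Lambda(\CC e,C)$ is the cone of $e$.

A $\fr g$-module is \emph{$\cZ$-finite} if it is killed by an ideal of finite codimension in $\cZ(\fr g)$. A complex is called $\cZ$-finite if each of its homology modules is; nothing is required of its terms.

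\begin{lemma}(\cite{CO})\label{L:CO}
If $\fr r\oplus\fr u$ is a Levi decomposition of a parabolic subalgebra and $C$ is a $\cZ$-finite complex of $\fr g$-modules, then $\Lambda(\fr u,C)$ is a $\cZ$-finite complex of $\fr r$-modules.
\end{lemma}

\begin{proof}
By the Casselman-Osborne theorem, $\cZ(\fr g)$ acts on the $\fr u$-homology of any $\fr g$-module through a Harish-Chandra homomorphism $\cZ(\fr g)\to\cZ(\fr r)$, which is finite. Now use the spectral sequence.
\end{proof}

Let $t\mapsto\exp(\ii t\eta)$ be a $2\pi$-periodic one-parameter subgroup of $K$. We call it a \emph{circle}, and we allow $\eta=0$. For a space $E$ on which $\eta$ acts, put $E[n]=\ker(\eta-n)$ ($n\in\mathbb Z$).

\begin{lemma}\label{L:circle}
Consider representations of the circle which are direct sums of a locally finite representation and a smooth Fr\'echet representation. Let $E$ be one of them, $B$ a complex of them, and $p$ a nonzero polynomial.
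\begin{enumerate}
\item[(i)] $B[n]$ is naturally a direct summand of $B$, and $H_j(B[n])=H_j(B)[n]$.
\item[(ii)] If $p(\eta)$ kills $H_j(B)$, then $H_j(B)=\bigoplus_{p(n)=0}H_j(B)[n]$.
\item[(iii)] $p(\eta)$ is bijective on $E/\bigoplus_nE[n]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Fourier expansion, $E$ is naturally the direct sum of the $E[n]$ with $p(n)=0$ and of a subspace on which $p(\eta)$ is bijective. The three statements follow.
\end{proof}

A parabolic subalgebra is called \emph{special} if it contains a stable Cartan subalgebra $\fr h$. The group $G$ has finitely many orbits on the variety of Borel subalgebras, and every Borel subalgebra contains a Cartan subalgebra defined over $\RR$ (\cite[\S2]{Wolf}). Such a Cartan subalgebra is $G$-conjugate to a stable one. Hence every parabolic subalgebra is $G$-conjugate to a special one.

Let $\fr q=\fr r\oplus\fr u$ be special, with $\fr h\subset\fr r$. Choose the differential $\xi\in\fr h$ of a cocharacter such that $\fr r$ is the centralizer of $\xi$ and $\fr u$ is the sum of its positive eigenspaces. We have $\theta\xi=-\bar\xi$, and $\theta\alpha=-\bar\alpha$ for each root $\alpha$. Put
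\[
\eta=\bar\xi-\xi,\qquad \fr l=\fr r\cap\bar{\fr r},\qquad \fr r^+=\fr r\cap\bar{\fr u},\qquad \fr r^-=\fr r\cap\theta\fr u .
\]
On $\fr r$ the element $\eta$ acts as $\bar\xi$ does. So $\fr r=\fr r^-\oplus\fr l\oplus\fr r^+$ is the decomposition by the sign of the eigenvalues of $\eta$, and
\[
\fr u^\sharp=\fr r^+\ltimes\fr u
\]
is the nilradical of a parabolic subalgebra with stable Levi factor $\fr l$. Let $L$ be the centralizer in $G$ of the center of $\fr l$. It is a group of the same kind as $G$, with maximal compact subgroup $K_L=K\cap L$. Since $\bar\eta=-\eta$ and $\theta\eta=\eta$, the element $\eta$ generates a circle in $K_L$ which is central in $L$. This notation is used for every special parabolic subalgebra below.

The next lemma is stated in \cite[\S6]{Bratten2}; for real $\fr q$ it is \cite[Proposition 2.24]{HS}. We include a proof.

\begin{lemma}\label{L:finite}
If $\fr r=\fr l$ and $W$ is a Harish-Chandra module of $G$, then $H_j(\fr u,W)$ is a Harish-Chandra module of $L$.
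\end{lemma}

\begin{proof}
An admissible $\cZ$-finite module has finite length (\cite[Chapter VII]{KV}), so by Lemma \ref{L:CO} it is enough to prove admissibility. Choose a $K$-stable good filtration of $W$. The $K_L$-multiplicities of $H_j(\fr u,W)$ are bounded by those of the $j$-th homology $E$ of the commutative Koszul complex $\bigwedge\fr u\otimes\gr W$. This is a finitely generated $\Sym(\fr g)$-module. It is killed by $\fr k+\fr u$ and by an ideal of finite codimension in $\Sym(\fr g)^G$. Identify $\fr g$ with its dual by a form invariant under $G$ and $\theta$. Then $E$ is a module over $\CC[Y]$, where
\[
Y=(\fr k+\fr u)^\perp=\fr l^{-\theta}\oplus(\fr u\cap\theta\fr u)^{-\theta}.
\]
Each $K_L$-isotypic component of $E$ is finitely generated over $\CC[Y]^{K_L}$. As $\eta=-\xi-\theta\xi$ is zero on $\fr l$ and negative on $\fr u\cap\theta\fr u$, this ring equals $\CC[\fr l^{-\theta}]^{K_L}$. By Chevalley's restriction theorem it is finite over $\Sym(\fr g)^G$. So the isotypic components are finite-dimensional.
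\end{proof}

Write $\fr n_{\fr b}$ for the nilradical of a Borel subalgebra $\fr b$, and put $\ell(\fr b)=\dim\fr b/(\fr b\cap\bar{\fr b})$. We say that $\fr b$ is an \emph{Iwasawa} Borel subalgebra if it lies in $\fr m\oplus\fr a\oplus\fr n$ for some minimal parabolic subgroup $MAN$ of $G$, where $MA$ is $\theta$-stable. In that case $\fr n_{\fr b}=(\fr n_{\fr b}\cap\fr m)\ltimes\fr n$. The Iwasawa Borel subalgebras are special and form one $K$-orbit.

\begin{lemma}\label{L:cases}
For a Borel subalgebra $\fr b$ containing a stable Cartan subalgebra $\fr h$, at least one of the following holds.
\begin{enumerate}
\item[(a)] $\fr b$ is an Iwasawa Borel subalgebra.
\item[(b)] $\fr b=s_\alpha\fr b'$, where $\fr b'\supset\fr h$, $\ell(\fr b')<\ell(\fr b)$, $\alpha$ is simple for $\fr b'$, and $\bar\alpha$ is a positive root for $\fr b'$ different from $\alpha$.
\item[(c)] There is a simple root $\beta$ such that $\fr b+\fr g_{-\beta}=\fr l\oplus\fr u$, where $\fr l\supset\fr h$ is stable, $\bar\beta=-\beta$ and $[\fr l_0,\fr l_0]\cong\fr{sl}(2,\RR)$. If $\fr b_L$ is an Iwasawa Borel subalgebra of $\fr l$, then $\fr b'=\fr b_L\oplus\fr u$ is special and $\ell(\fr b')<\ell(\fr b)$.
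\end{enumerate}
\end{lemma}

\begin{proof}
The number $\ell(\fr b)$ counts the positive roots with negative conjugate. Suppose that a simple root $\beta$ has $\bar\beta<0$ and $\bar\beta\neq-\beta$. Reflection in $\beta$ removes $\beta$ and $-\bar\beta$ from this count and adds nothing, so (b) holds with $\alpha=-\beta$. Suppose next that a simple root $\beta$ is noncompact imaginary. Then (c) holds, because $\fr b\cap\bar{\fr b}=\fr h\oplus(\fr u\cap\bar{\fr u})$ and $\fr b'\cap\bar{\fr b}'=\fr b_L\oplus(\fr u\cap\bar{\fr u})$.

Otherwise each simple root is compact imaginary or has positive conjugate. The parabolic subalgebra containing $\fr b$ and attached to the imaginary simple roots then contains the conjugates of its generators, so it is real. The derived algebra of its Levi factor lies in $\fr k$. It is therefore a minimal real parabolic subalgebra, and (a) holds.
\end{proof}

A \emph{comparison map} is a $(\fr g,K)$-equivariant chain map $\iota:D\to C$, where $D$ is a $\cZ$-finite complex of $(\fr g,K)$-modules and $C$ is a $\cZ$-finite SF complex. We call it a \emph{$\fr b$-equivalence} if $\Lambda(\fr n_{\fr b},\iota)$ is a quasi-isomorphism.

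\begin{theorem}(\cite{HT3}, \cite[Theorem 5.2]{LLY})\label{T:minimal}
For a Casselman-Wallach representation $V$ and a minimal parabolic subgroup $MAN$, the maps $H_j(\fr n,V_K)\to H_j(\fr n,V)$ are bijective.
\end{theorem}

By \eqref{E:stages}, $V_K\to V$ is therefore a $\fr b$-equivalence for each Iwasawa Borel subalgebra $\fr b$.

\section{Complex roots and completeness}\label{S:complex}

Let $e$ be an endomorphism of a vector space $H$. We say that $H$ is \emph{$e$-complete} if the map
\[
\delta:H^{\NN}\to H^{\NN},\qquad (h_k)_k\mapsto(h_k-eh_{k+1})_k
\]
is bijective. This is the usual notion of derived completeness. We verify it by constructing formal sums $\sum e^kh_k$, as in the theory of contramodules (\cite{Positselski}). The reason such sums exist in the next lemma is that $\exp(ze+\bar z\bar e)$ has polynomial growth and is holomorphic in $z$ up to homotopy.

\begin{lemma}\label{L:Liouville}
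Let $\fr v\subset\fr v'=\fr v\oplus\CC e$ be subalgebras of the nilradical of a Borel subalgebra, with $[\fr v',\fr v']\subset\fr v$ and $\bar e\in\fr v$. Then $H_j(\fr v,C)$ is $e$-complete for every SF complex $C$.
\end{lemma}

\begin{proof}
Put $B=\Lambda(\fr v,C)$ and $H=H_j(B)$. Let $Z\subset B_j$ be the NF space of cycles, and write $\equiv$ for congruence modulo $dB_{j+1}$. For $z=x+\ii y\in\CC$, the element $ze+\bar z\bar e$ of $\fr g_0\cap\fr v'$ is nilpotent. So $g(z)=\exp(ze+\bar z\bar e)\in G$ is polynomial in $(x,y)$, normalizes $\fr v$, and acts on $B$ by chain automorphisms. Since $\fr v$ contains $\bar e$ and $[\fr v',\fr v']$, there are polynomial maps $Y_1,Y_2,Y_3:\RR^2\to\fr v$ such that, as operators on $B$,
\[
\partial_zg=g\,(e+Y_1),\qquad\partial_{\bar z}g=g\,Y_2,\qquad e\,g=g\,(e+Y_3).
\]
By moderate growth, $I(\phi)=\int_\CC g(z)\phi(z)\,dx\,dy$ defines a chain map $\cS(\CC,B)\to B$. If $\phi\in\cS(\CC,Z)$, then $I(Y_a\phi)=dI(s_{Y_a}\phi)\equiv0$ by \eqref{E:homotopy}. Integration by parts gives, for such $\phi$,
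\begin{equation}\label{E:parts}
I(\partial_{\bar z}\phi)\equiv0,\qquad I(-\partial_z\phi)\equiv I(e\phi)\equiv eI(\phi).
\end{equation}

Define the moments $m_k(\phi)=\frac1{k!}\int_\CC z^k\phi(z)\,dx\,dy$. The sequence
\begin{equation}\label{E:moments}
0\longrightarrow\cS(\CC)\xrightarrow{\ \partial_{\bar z}\ }\cS(\CC)\xrightarrow{\ (m_k)\ }\CC^{\NN}\longrightarrow0
\end{equation}
is exact. Indeed, up to nonzero constants the Fourier transform turns $\partial_{\bar z}$ into multiplication by $\zeta$, and $m_k$ into $\psi\mapsto\partial_{\bar\zeta}^k\psi(0)$. Surjectivity is then Borel's lemma. If all these derivatives vanish, the Taylor series of $\psi$ at $0$ is divisible by $\zeta$. By Borel's lemma again, $\psi$ differs from an element of $\zeta\cS(\CC)$ by a function flat at $0$, and such a function is divisible by $\zeta$. The sequence \eqref{E:moments} stays exact after tensoring with $Z$ or $B_{j+1}$.

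Given $(h_k)\in H^\NN$, choose $\phi\in\cS(\CC,Z)$ such that $m_k(\phi)$ represents $h_k$ for all $k$. Put $\Sigma(h_0,h_1,\dots)=[I(\phi)]\in H$. To see that this is well defined, suppose that $m_k(\phi)=dw_k$ for all $k$. Choose $\phi'\in\cS(\CC,B_{j+1})$ with moments $w_k$. Then $\phi-d\phi'\in\partial_{\bar z}\cS(\CC,Z)$, so $I(\phi)\equiv0$ by \eqref{E:parts}. The moments of $-\partial_z\phi$ are $0,m_0(\phi),m_1(\phi),\dots$, so \eqref{E:parts} also gives
\begin{equation}\label{E:sum1}
\Sigma(0,h_0,h_1,\dots)=\Sigma(eh_0,eh_1,\dots)=e\,\Sigma(h_0,h_1,\dots).
\end{equation}

Take a radial function $\rho\in C_c^\infty(\CC)$ of integral $1$. Its moments are $1,0,0,\dots$. The function $\kappa(z)=-\frac1{\pi z}\int_{|w|>|z|}\rho$ is integrable with compact support, and $\partial_{\bar z}\kappa$ is $\rho$ minus the Dirac measure at $0$. For $v\in Z$ we get
\[
I(\rho v)-v=-\int_\CC\kappa\,gY_2v\,dx\,dy=-d\int_\CC\kappa\,g\,s_{Y_2}v\,dx\,dy .
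\]
Hence
\begin{equation}\label{E:sum2}
\Sigma(h,0,0,\dots)=h.
\end{equation}
By \eqref{E:sum1} and \eqref{E:sum2}, the linear map $(h_k)_k\mapsto(\Sigma(h_k,h_{k+1},\dots))_k$ is a two-sided inverse of $\delta$.
\end{proof}

\begin{proposition}\label{P:weights}
Let $\fr q=\fr r\oplus\fr u$ be special, and fix $j$.
\begin{enumerate}
\item[(i)] If $D$ is a $\cZ$-finite complex of $(\fr g,K)$-modules, then $H_j(\fr u,D)[n]=0$ for $n\ll0$.
\item[(ii)] If $C$ is a $\cZ$-finite SF complex, then $H_j(\fr u,C)[n]=0$ for $n\ll0$, and the weight projections give a bijection
\[
H_j(\fr u,C)\longrightarrow\prod_nH_j(\fr u,C)[n].
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Put $H=H_j(\fr u,D)$. The space of invariants $H^{\fr r^-}$ is, up to a twist, the top $\fr r^-$-homology of $H$. Two applications of Lemma \ref{L:CO} show that $\eta$ has only finitely many eigenvalues on it. For $f\in\fr r^-$ we have $\theta f\in\fr u$, so $f$ acts on $H$ as $f+\theta f$ does. The elements $f+\theta f$ lower $\eta$-weights, and together with $\eta$ they lie in $\fr k\cap\fr q$, which acts locally finitely on $\Lambda(\fr u,D)$. So every vector of $H$ is killed by a power of $\fr r^-$. If $H[n]\neq0$, it follows that $H^{\fr r^-}$ has a weight $\leq n$. This bounds $n$ from below.

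(ii) Let $e_1,\dots,e_s$ be a basis of root vectors of $\fr r^+$, in order of nonincreasing $\eta$-weight. Put $\fr v_t=\fr u+\CC e_1+\dots+\CC e_t$. Then $[\fr v_t,\fr v_t]\subset\fr v_{t-1}$ and $\bar e_t\in\fr u$, so Lemma \ref{L:Liouville} applies to $\fr v_{t-1}\subset\fr v_t$. We prove (ii) for all $j$, with $\fr v_t$ in place of $\fr u$, by descending induction on $t$. For $\fr v_s=\fr u^\sharp$ it follows from Lemmas \ref{L:CO} and \ref{L:circle}(ii), since $\eta$ is central in $\fr l$.

Assume it for $\fr v_t$. Put $B=\Lambda(\fr v_{t-1},C)$ and $e=e_t$, and let $a>0$ be the weight of $e$. By \eqref{E:stages} there are exact sequences
\[
H_j(B)[n-a]\xrightarrow{\ e\ }H_j(B)[n]\longrightarrow H_j(\fr v_t,C)[n].
\]
So for $n\ll0$ every $h_0\in H_j(B)[n]$ extends to a sequence with $h_k=eh_{k+1}$. As $\delta$ is injective, $h_0=0$.

Now put $\widehat B=\prod_nB[n]$. Its homology $\prod_nH_j(B)[n]$ is $e$-complete, because a series $\sum_ke^kh_k$ has only finitely many nonzero terms in each weight. Thus $\delta$ is a quasi-isomorphism on $B^\NN$ and on $\widehat B^\NN$. It is then one on $Q^\NN$, where $Q$ is the cone of $B\to\widehat B$. In other words, each $H_j(Q)$ is $e$-complete. The induction hypothesis says that $\Lambda(\CC e,Q)$ is exact, so $e$ is bijective on $H_j(Q)$. For $h\in H_j(Q)$ the sequence $(e^{-k}h)_k$ lies in $\ker\delta$. Hence $Q$ is exact.
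\end{proof}

\begin{corollary}\label{C:reflection}
Let $\fr b$ be a special Borel subalgebra, and $\alpha$ a simple root such that $\bar\alpha$ is positive and different from $\alpha$. A comparison map which is a $\fr b$-equivalence is also an $s_\alpha\fr b$-equivalence.
\end{corollary}

\begin{proof}
Take $\fr q=\fr b+\fr g_{-\alpha}$, so that $\fr r^\pm=\fr g_{\pm\alpha}$ and $\fr l=\fr h$. Let $\iota$ be the map and $Q$ the cone of $\Lambda(\fr u,\iota)$. By hypothesis a root vector in $\fr g_\alpha$ maps $H_j(Q)[n]$ bijectively onto $H_j(Q)[n+\alpha(\eta)]$, and $\alpha(\eta)>0$. By Proposition \ref{P:weights} these spaces vanish for $n\ll0$. So every $Q[n]$ is exact, and hence so is every $\Lambda(\fr g_{-\alpha},Q)[n]$. By Lemmas \ref{L:CO} and \ref{L:circle}(ii), $\Lambda(\fr g_{-\alpha},Q)$ is exact.
\end{proof}

\section{A vanishing result on the flag variety}\label{S:flag}

The ideas of recovering a representation from its homology along the flag variety, and of moving between Borel subalgebras along simple roots, come from Beilinson-Bernstein (\cite{BB}) and Hecht-Taylor (\cite{HT1}). We use them with Schwartz sections, which we filter by orbits as in \cite{CHM}.

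Let $X$ be the variety of Borel subalgebras of $\fr g$, regarded as a compact Nash manifold. Let $\mathcal N\subset X\times\fr g$ be the holomorphic bundle whose fibre $\fr n_x$ at $x$ is the nilradical of $x$. It is isomorphic to the holomorphic cotangent bundle. Fix an SF complex $C$. For a Nash vector bundle $\cE$ on a Nash submanifold $Y\subset X$, put
\[
\cK(Y,\cE)=\cS\bigl(Y,\cE\otimes\textstyle\bigwedge\mathcal N\bigr)\hot C,
\]
with the differential given at each point $x$ by that of $\Lambda(\fr n_x,C)$. This differential is linear over functions and depends holomorphically on $x$. For a $G$-stable open set $U\subset X$ we can therefore form the total complex $\cT(U)$ of
\[
\cK(U,\Omega^{0,0})\xrightarrow{\ \bar\partial\ }\cK(U,\Omega^{0,1})\xrightarrow{\ \bar\partial\ }\cdots,
\]
where $(0,q)$-forms have degree $-q$. It is a complex of $\fr g$-modules under the diagonal action.

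We use three facts from Nash geometry.
\begin{enumerate}
\item[(N1)] A surjective Nash submersion has Nash sections over the members of a finite semialgebraic open cover of the base (\cite[\S2.4]{AG2}).
\item[(N2)] For a finite semialgebraic open cover $Y=\bigcup Y_a$, there are tempered functions $\rho_a$ with sum $1$ such that $\rho_a\cS(Y,\cE)\subset\cS(Y_a,\cE)$ (\cite[\S5]{AG1}).
\item[(N3)] For a closed Nash submanifold $O\subset U$, the filtration of $\cS(U,\cE)/\cS(U-O,\cE)$ by order of vanishing along $O$ is separated and complete. Its graded pieces are $\cS(O,\Sym^p(N_O^*)\otimes\cE)$, where $N_O^*$ is the complexified conormal bundle (\cite[Propositions 8.2 and 8.3]{CS}).
\end{enumerate}

\begin{lemma}\label{L:excision}
Let $Z\subset X$ be closed and $G$-stable. If $\Lambda(\fr n_x,C)$ is exact for all $x\in Z$, then extension by zero $\cT(X-Z)\to\cT(X)$ is a quasi-isomorphism.
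\end{lemma}

\begin{proof}
We first show that $\cK(O,\cE)$ is exact for every orbit $O=Gx\subset Z$ and every $\cE$. By (N1), $O$ has a finite cover by semialgebraic open sets $O_a$ over which $\cE$ is trivial and $G\to O$ has a Nash section $\sigma_a$. By moderate growth, $\phi\mapsto(y\mapsto\sigma_a(y)\phi(y))$ identifies $\cK(O_a,\cE)$ with a finite sum of copies of $\cS(O_a)\hot\Lambda(\fr n_x,C)$. This complex is exact. By (N2), a cycle of $\cK(O,\cE)$ is a sum of cycles of the $\cK(O_a,\cE)$, so it is a boundary.

One passes from $X-Z$ to $X$ by finitely many inclusions $U-O\subset U$, with $U$ open and $G$-stable and $O\subset Z$ an orbit closed in $U$. Tensor (N3) with the terms of $C$. We find that $\cK(U,\Omega^{0,q})/\cK(U-O,\Omega^{0,q})$ is the inverse limit of a tower of surjections of complexes. The tower starts from $0$, and its successive kernels are $\cK(O,\Sym^p(N_O^*)\otimes\Omega^{0,q})$. So all members of the tower are exact, and by surjectivity the limit is exact. As only finitely many $q$ occur, $\cT(U)/\cT(U-O)$ is exact.
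\end{proof}

\begin{lemma}\label{L:global}
The complex $\cT(X)$ has a finite filtration by $\fr g$-stable subcomplexes such that, as $\fr g$-modules,
\[
H_j(\gr_p\cT(X))\cong H^{p,p}(X)\otimes H_j(C),\quad 0\leq p\leq\dim_\CC X,
\]
with trivial action on $H^{p,p}(X)$. If $\cT(X)$ is exact, then so is $C$.
\end{lemma}

\begin{proof}
Filter by the degree $p$ in $\bigwedge\mathcal N$. The $p$-th graded piece is the Dolbeault complex of $(p,\bullet)$-forms, with $(p,q)$-forms in degree $p-q$, tensored with $C$. Since $H^{p,q}(X)=0$ for $q\neq p$, a choice of representing forms gives a quasi-isomorphism from $H^{p,p}(X)$, placed in degree $0$, to this Dolbeault complex. It remains one after applying $\hot\,C$. The resulting isomorphism $[\omega]\otimes[v]\mapsto[\omega\otimes v]$ is independent of the choice and is $\fr g$-equivariant.

Suppose that $C$ is not exact, and let $j$ be minimal with $H_j(C)\neq0$. All graded pieces have $H_{j-1}=0$. So $H_j(\cT(X))$ maps onto the $j$-th homology of the top graded piece, which is $H_j(C)\neq0$.
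\end{proof}

\begin{lemma}\label{L:SL2}
Let $C$ be a $\cZ$-finite SF complex for $\SL(2,\RR)$. If $\Lambda(\fr n_x,C)$ is exact for one real point $x$ of $X=\mathbb P^1(\CC)$, then it is exact for all $x\in X$.
\end{lemma}

\begin{proof}
By conjugation it is exact on $\mathbb P^1(\RR)$. We prove exactness at the point $\ii$ of the upper half plane $\mathbb H$; the lower half plane is symmetric. Put
\[
e=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
Y_z=\begin{pmatrix}z&-z^2\\1&-z\end{pmatrix},\qquad
J=\begin{pmatrix}1/2&-\ii\\0&-1/2\end{pmatrix}.
\]
Then $\fr n_\infty=\CC e$, $\fr n_z=\CC Y_z$, $\Ad(\exp te)Y_z=Y_{z+t}$ and $[J,Y_\ii]=-Y_\ii$.

By hypothesis $e$ is bijective on the homology of $C$. By Lemma \ref{L:global} it is bijective on the homology of $\cT(X)$. By Lemma \ref{L:excision} the latter contains the homology of $\cT(\mathbb H)$ as a $\fr g$-stable direct summand. So $\Lambda(\CC e,\cT(\mathbb H))$ is exact. Write $z=x+\ii y$ and use the Nash frames $Y_z$ and $d\bar z$ over $\mathbb H$. This exact complex becomes the Koszul complex of the three commuting chain endomorphisms
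\[
e-\partial_x,\qquad Y_z,\qquad\partial_x+\ii\partial_y
\]
of $\cS(\mathbb H,C)$. The substitution $\phi(z)=\exp(xe)\psi(z)$ is an automorphism of $\cS(\mathbb H,C)$, and it changes them into $-\partial_x$, $Y_{\ii y}$ and $\partial_x+e+\ii\partial_y$. Now $\partial_x$ is injective, and integration over $x$ identifies its cokernel with $\cS(\RR_{>0},C)$. Hence the Koszul complex of $Y_{\ii y}$ and $e+\ii\partial_y$ on $\cS(\RR_{>0},C)$ is exact.

The substitution $\psi(y)=\diag(y^{1/2},y^{-1/2})\chi(y)$ changes these two operators into $yY_\ii$ and $\ii y^{-1}(y\partial_y+J)$. Rescale the four copies of $\cS(\RR_{>0},C)$ by constants and powers of $y$. The first operator becomes $Y_\ii$. The second becomes $y\partial_y+J-1$ on the source of $Y_\ii$, and $y\partial_y+J$ on its target. Put $B=\Lambda(\fr n_\ii,C)$, with its natural action of $J$. We have shown that $y\partial_y+J$ is a quasi-isomorphism of $\cS(\RR_{>0},B)$.

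For $c\in\CC$, the Mellin transform $\mu_c(\chi)=\int_0^\infty y^{c-1}\chi(y)\,dy$ is a chain map onto $B$. It has a chain section $v\mapsto\chi_0v$, for a suitable $\chi_0\in C_c^\infty(\RR_{>0})$, and $\mu_c\circ(y\partial_y+J)=(J-c)\circ\mu_c$. So $J-c$ is surjective on $H_j(B)$ for every $c$. By Lemma \ref{L:CO}, a nonzero polynomial in $J$ kills $H_j(B)$. Therefore $H_j(B)=0$.
\end{proof}

\begin{theorem}\label{T:vanishing}
Let $C$ be a $\cZ$-finite SF complex for $G$. If $\Lambda(\fr n_{\fr b},C)$ is exact for an Iwasawa Borel subalgebra $\fr b$, then $C$ is exact.
\end{theorem}

\begin{proof}
We show that $\Lambda(\fr n_{\fr b},C)$ is exact for every special $\fr b$, by induction on $\ell(\fr b)$ through the cases of Lemma \ref{L:cases}. Case (a) is the hypothesis, up to $K$-conjugacy. In case (b), apply Corollary \ref{C:reflection} to $\fr b'$ and the comparison map $0\to C$. In case (c), an algebraic homomorphism $\SL(2,\RR)\to L$ makes $\Lambda(\fr u,C)$ an SF complex for $\SL(2,\RR)$, and it is $\cZ$-finite by Lemma \ref{L:CO}. By \eqref{E:stages}, the statement for $\fr b'$ is the hypothesis of Lemma \ref{L:SL2} for this complex, and the conclusion of that lemma gives the statement for $\fr b$.

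By $G$-conjugacy, $\Lambda(\fr n_x,C)$ is exact for all $x\in X$. Lemma \ref{L:excision} with $Z=X$ shows that $\cT(X)$ is exact. Lemma \ref{L:global} finishes the proof.
\end{proof}

\section{Schwartz resolutions}\label{S:Schwartz}

In this section we turn Theorem \ref{T:vanishing} into a criterion for the homology of an SF complex to be a smooth globalization.

Let $\cF(G)$ be one of the convolution algebras $\cE'(G)$, $\mathcal D(G)$, $\cS(G)$ of compactly supported distributions, compactly supported smooth measures, and Schwartz measures. For a $(\fr g,K)$-module $W$, let $W^\cF$ be the quotient of $\cF(G)\otimes W$ by the span of the elements
\[
(\phi*a)\otimes w-\phi\otimes aw,\qquad a\in\fr g\text{ or }a\in K.
\]
With the left action on $\cF(G)$, this is a right exact functor to $\fr g$-modules. There are natural maps
\begin{equation}\label{E:zigzag}
W\longrightarrow W^{\cE'}\longleftarrow W^{\mathcal D}\longrightarrow W^{\cS},
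\end{equation}
the first of which is given by the Dirac measure at $1$. A $(\fr g,K)$-map $\iota$ from $W$ to a smooth Fr\'echet representation $E$ of moderate growth gives maps $\iota^\cF:W^\cF\to E$, $\phi\otimes w\mapsto\phi\cdot\iota(w)$. They are compatible with \eqref{E:zigzag}.

A \emph{standard projective} is a module $P=\cU(\fr g)\otimes_{\cU(\fr k)}\tau$, with $\tau$ a finite-dimensional representation of $K$. For it, $P^\cF$ is the space of $(\fr k,K)$-coinvariants of $\cF(G)\otimes\tau$. Averaging identifies this with the space of $K$-invariants, because the Laplacian of $K$ is invertible on the complement of the $K^\circ$-invariants. Fix an Iwasawa decomposition $G=SK$, with $S=NA$. Then, as $\fr s$-modules,
\begin{equation}\label{E:Iwasawa}
P=\cU(\fr s)\otimes\tau,\qquad P^\cF=\cF(S)\otimes\tau .
\end{equation}
Morphisms of standard projectives induce $G$-invariant differential operators. So a complex $P$ of standard projectives gives an SF complex $P^\cS$, and the maps $\iota^\cS$ on its terms are continuous.

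Let $T_p$ be the left derived functors of $W\mapsto W^\cS$. For a complex $P$ of standard projectives there is a convergent spectral sequence
\begin{equation}\label{E:hyper}
T_p(H_q(P))\Longrightarrow H_{p+q}(P^\cS).
\end{equation}

\begin{lemma}\label{L:Schwartz}
Let $\iota:P\to C$ be a comparison map, where $P$ is a complex of standard projectives. If $\iota$ is a $\fr b$-equivalence for an Iwasawa Borel subalgebra $\fr b$, then $\iota^\cS:P^\cS\to C$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The algebra $\cZ(\fr g)$ commutes with $\cS(G)$ under convolution. So an ideal of $\cZ(\fr g)$ which kills $W$ also kills every $T_p(W)$. By \eqref{E:hyper}, $P^\cS$ is $\cZ$-finite. Hence the cone $Q$ of $\iota^\cS$ is a $\cZ$-finite SF complex.

We may assume that $\fr b\subset\fr m\oplus\fr s$. Put
\[
\fr s'=\fr a\ltimes\fr n_{\fr b}=(\fr n_{\fr b}\cap\fr m)\ltimes\fr s,
\]
and regard each $\lambda\in\fr a^*$ as a character $\CC_\lambda$ of $\fr s'$. The complex $\Lambda(\fr s,\cF(S))$ is the de Rham complex, with coefficients of class $\cF$, of the Nash manifold $S\cong\RR^{\dim N}\times\RR_{>0}^{\dim A}$. By the Poincar\'e lemma, applied one variable at a time, its homology is $\CC$ in degree $0$ and is detected by the total mass. The same is true for $\cU(\fr s)\subset\cE'(S)$. Multiplication by a character of $S$ preserves all four spaces and removes a twist by $\CC_\lambda$. By \eqref{E:Iwasawa}, the maps \eqref{E:zigzag} therefore induce isomorphisms on $H_*(\fr s,\cdot\otimes\CC_\lambda)$ for each term of $P$, and hence for $P$. By \eqref{E:stages} they induce isomorphisms on $H_*(\fr s',\cdot\otimes\CC_\lambda)$. So does $\iota$, by hypothesis and \eqref{E:stages}, and then so does $\iota^\cS$.

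Thus $\Lambda(\fr a,\Lambda(\fr n_{\fr b},Q)\otimes\CC_\lambda)$ is exact for all $\lambda$. Suppose that $H=H_j(\fr n_{\fr b},Q)\neq0$, with $j$ minimal. Then $H_0(\fr a,H\otimes\CC_\lambda)=0$ for all $\lambda$. This is impossible, since by Lemma \ref{L:CO} $H$ is a module over a finite-dimensional quotient of $\cU(\fr a)$. So $\Lambda(\fr n_{\fr b},Q)$ is exact, and $Q$ is exact by Theorem \ref{T:vanishing}.
\end{proof}

\begin{corollary}\label{C:flat}
For a Harish-Chandra module $W$, the map $W^\cS\to W_\infty$ is bijective, and $T_p(W)=0$ for $p>0$.
\end{corollary}

\begin{proof}
Take a resolution $P\to W$ by standard projectives. By Theorem \ref{T:minimal}, Lemma \ref{L:Schwartz} applies to $P\to W_\infty$.
\end{proof}

Vanishing statements of this type were announced in \cite{KS}. Combining them with the Iwasawa decomposition to compute $\fr n$-homology is the idea of \cite{BO}. Theorem \ref{T:vanishing} has allowed us to argue in the opposite direction.

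Call a comparison map $D\to C$ \emph{good} if all $H_j(D)$ are Harish-Chandra modules and the map is a $\fr b$-equivalence for the Iwasawa Borel subalgebras $\fr b$.

\begin{proposition}\label{P:criterion}
If $\iota:D\to C$ is good, then the differentials of $C$ have closed images, and $H_j(\iota)$ extends to an isomorphism of Fr\'echet representations $H_j(D)_\infty\cong H_j(C)$.
\end{proposition}

\begin{proof}
Since $\cU(\fr g)$ is Noetherian and the $H_j(D)$ are finitely generated, there is a quasi-isomorphism $P\to D$ with $P$ a complex of standard projectives. We may replace $D$ by $P$. Put $W=H_j(P)$. By Corollary \ref{C:flat}, the sequence \eqref{E:hyper} collapses, and its edge map $W_\infty=W^\cS\to H_j(P^\cS)$ is bijective. With Lemma \ref{L:Schwartz} we obtain a $G$-equivariant linear bijection
\[
\gamma:W_\infty\to H_j(C),\qquad\gamma(\phi\cdot[v])=[\phi\cdot\iota(v)],
\]
where $\phi\in\cS(G)$ and $v\in P_j$ is a cycle.

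Choose a standard projective $P'$ mapping onto the cycles in $P_j$, and let $Z\subset C_j$ be the space of cycles. We get continuous maps $\pi:(P')^\cS\to W_\infty$ and $\sigma:(P')^\cS\to Z$, with $\pi$ surjective and $[\sigma(u)]=\gamma\pi(u)$. The map
\[
(P')^\cS\oplus C_{j+1}\to Z,\qquad(u,w)\mapsto\sigma(u)+dw
\]
is a continuous surjection of Fr\'echet spaces, hence a quotient map. The preimage of $dC_{j+1}$ is the closed subspace $\ker\pi\oplus C_{j+1}$. So $dC_{j+1}$ is closed. By the open mapping theorem, applied first to $\pi$ and then to $\gamma$, the map $\gamma$ is a topological isomorphism. Letting $\phi$ run through an approximate identity shows that $\gamma$ extends $H_j(\iota)$.
\end{proof}

\begin{lemma}\label{L:good}
Direct summands of good maps are good. So are their tensor products with finite-dimensional algebraic representations. Given an equivariant morphism from a short exact sequence of complexes of $(\fr g,K)$-modules to a short exact sequence of SF complexes, if two of its three components are good, then so is the third.
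\end{lemma}

\begin{proof}
The first statement is clear, and the last follows from long exact sequences. Tensoring with a finite-dimensional algebraic representation $F$ preserves Harish-Chandra modules, and it preserves $\cZ$-finiteness by Kostant's theorem (\cite[Theorem 7.133]{KV}). It preserves $\fr b$-equivalences because $F$ has a filtration with trivial $\fr n_{\fr b}$-modules as graded pieces.
\end{proof}

\section{The comparison theorem for parabolic subalgebras}\label{S:main}

Throughout this section $V$ is a Casselman-Wallach representation of $G$.

\subsection{Comparison theorems}

\begin{theorem}\label{T:Borel}
For every special Borel subalgebra $\fr b$ and every $j$, the map $H_j(\fr n_{\fr b},V_K)\to H_j(\fr n_{\fr b},V)$ is bijective.
\end{theorem}

\begin{proof}
We use induction on $\ell(\fr b)$ and Lemma \ref{L:cases}. Case (a) follows from Theorem \ref{T:minimal}, and case (b) from Corollary \ref{C:reflection}.

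In case (c), the map $\Lambda(\fr u,V_K)\to\Lambda(\fr u,V)$ is good for the group $L$. This follows from Lemmas \ref{L:CO} and \ref{L:finite} and the induction hypothesis for $\fr b'$. By Proposition \ref{P:criterion}, $E=H_j(\fr u,V)$ is a Casselman-Wallach representation of $L$ with $E_{K_L}=H_j(\fr u,V_K)$. As $\fr n_{\fr b}=\fr g_\beta\ltimes\fr u$, it remains to show that $H_*(\fr g_\beta,E/E_{K_L})=0$.

The coroot $h$ of $\beta$ generates a circle in $K_L$. The algebra $\fr k\cap\fr l$ is spanned by $h$ and central elements of $\fr l$, and the latter act locally finitely on $E$. So $E_{K_L}$ is the sum of the eigenspaces of $h$. By Lemma \ref{L:circle}(iii), every nonzero polynomial in $h$ is bijective on $\Lambda(\fr g_\beta,E/E_{K_L})$. By Lemma \ref{L:CO}, some such polynomial kills the homology of this complex. The homology is therefore zero.
\end{proof}

\begin{theorem}\label{T:main}
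Let $\fr q$ be any parabolic subalgebra of $\fr g$, with nilradical $\fr u$. Let $F$ be a finite-dimensional algebraic representation of the corresponding parabolic subgroup of $\mathbf G(\CC)$.
\begin{enumerate}
\item[(i)] The spaces $H_j(\fr u,F\otimes V)$ are Hausdorff.
\item[(ii)] Suppose that $\fr q$ is special, and let $L$ and $\eta$ be as in \S\ref{S:prelim}. Then $W_{j,n}=H_j(\fr u,F\otimes V_K)[n]$ is a Harish-Chandra module of $L$, and it is zero for $n\ll0$. The inclusion $V_K\subset V$ identifies $(W_{j,n})_\infty$ with $H_j(\fr u,F\otimes V)[n]$. The weight projections give an isomorphism of Fr\'echet representations of $L$,
\[
H_j(\fr u,F\otimes V)\cong\prod_n(W_{j,n})_\infty .
\]
\item[(iii)] Suppose that $\fr q$ has a stable Levi factor. Then $H_j(\fr u,F\otimes V_K)$ is a Harish-Chandra module of $L$, and $V_K\subset V$ induces an isomorphism of Fr\'echet representations of $L$,
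\[
H_j(\fr u,F\otimes V_K)_\infty\cong H_j(\fr u,F\otimes V).
\]
\end{enumerate}
The same statements hold for $\fr u$-cohomology.
\end{theorem}

\begin{proof}
Statement (i) is invariant under $G$-conjugation, so we assume throughout that $\fr q$ is special. We establish two claims.
\begin{enumerate}
\item[(A)] The map $\Lambda(\fr u,F\otimes V)\to\prod_n\Lambda(\fr u,F\otimes V)[n]$ is a quasi-isomorphism.
\item[(B)] Each map $\iota_n:\Lambda(\fr u,F\otimes V_K)[n]\to\Lambda(\fr u,F\otimes V)[n]$ is good for $L$, and both complexes are exact for $n\ll0$.
\end{enumerate}

First let $F=\CC$. Claim (A) and the exactness for $n\ll0$ are Proposition \ref{P:weights}. In particular $\iota_n$ is good for $n\ll0$. If $\fr b_L$ is an Iwasawa Borel subalgebra of $\fr l$, then $\fr b_L\oplus\fr u^\sharp$ is a special Borel subalgebra of $\fr g$. By Theorem \ref{T:Borel} and Lemmas \ref{L:CO} and \ref{L:finite}, the map
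\[
\iota^\sharp:\Lambda(\fr u^\sharp,V_K)\to\Lambda(\fr u^\sharp,V)
\]
is good for $L$. Hence so is its summand $\iota^\sharp_n$ of weight $n$. Filter $\Lambda(\fr u^\sharp,\cdot)=\Lambda(\fr r^+,\Lambda(\fr u,\cdot))$ by the degree $p$ in $\bigwedge\fr r^+$. Up to a shift, the $p$-th graded piece of $\iota_n^\sharp$ is
\[
\bigoplus_m\bigl({\textstyle\bigwedge^p}\fr r^+\bigr)[m]\otimes\iota_{n-m}.
\]
For $p=0$ this is $\iota_n$, and for $p>0$ only weights $m>0$ occur. By Lemma \ref{L:good} and induction on $n$, every $\iota_n$ is good.

Next suppose that $\fr u$ acts trivially on $F$. Then
\[
\Lambda(\fr u,F\otimes\cdot)[n]=\bigoplus_mF[m]\otimes\Lambda(\fr u,\cdot)[n-m],
\]
so (A) and (B) follow from the first case and Lemma \ref{L:good}. An arbitrary $F$ has a finite filtration with graded pieces of this kind. The five lemma gives (A) for it, and Lemma \ref{L:good} gives (B).

By (B) and Proposition \ref{P:criterion}, $H_j(\Lambda(\fr u,F\otimes V)[n])$ is the Fr\'echet space $(W_{j,n})_\infty$. So the weight projections define a continuous map from the $j$-cycles of $\Lambda(\fr u,F\otimes V)$ to $\prod_n(W_{j,n})_\infty$. By (A) this map is onto and its kernel is the space of boundaries, which is therefore closed. This proves (i), and (ii) follows by the open mapping theorem.

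In (iii) we may take $\fr r=\fr l$. Then $\eta$ is central in $\fr r$. By Lemma \ref{L:CO} and the filtration of $F$, only finitely many $W_{j,n}$ are nonzero, so (iii) follows from (ii). Finally, put $s=\dim\fr u$. Poincar\'e duality identifies the cochain complex of $F\otimes V$ with $\Lambda(\fr u,\bigwedge^s\fr u^*\otimes F\otimes V)$, with degree $j$ going to $s-j$, and likewise for $V_K$. This gives the cohomological statements.
\end{proof}

The product in (ii) can be infinite. Take $G=\SL(2,\CC)$, so that $\fr g=\fr{sl}_2\oplus\fr{sl}_2$, and let $\fr q$ be the sum of the first factor and a Borel subalgebra of the second. Let $V$ be a principal series whose infinitesimal character is nonintegral on the first factor. Then $H_0(\fr u,V_K)$ is a nonzero module over that factor with the same infinitesimal character, so it is infinite-dimensional. Here $L$ is a Cartan subgroup, and each $W_{0,n}$ is finite-dimensional.

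\begin{corollary}[Vogan's conjecture for $W_\infty$ and $W_{-\infty}$]\label{C:Vogan}
Let $\fr q=\fr l\oplus\fr u$ be a $\theta$-stable parabolic subalgebra, with $\fr l=\fr q\cap\bar{\fr q}$, and let $W$ be a Harish-Chandra module. Then the spaces $H^j(\fr u,W_{\pm\infty})$ are Hausdorff, and there are natural isomorphisms of representations of $L$,
\[
H^j(\fr u,W_\infty)\cong H^j(\fr u,W)_\infty,\qquad H^j(\fr u,W_{-\infty})\cong H^j(\fr u,W)_{-\infty}.
\]
\end{corollary}

\begin{proof}
The statement for $W_\infty$ is the cohomological form of Theorem \ref{T:main}(iii). Bratten and Corti proved that, for such $\fr q$, the statement holds for a canonical globalization if and only if it holds for the dual globalization (\cite[Proposition 4.3 and Theorem 5.1]{BC}).
\end{proof}

\subsection{Closedness}

As usual, $\fr u^kV$ denotes the algebraic span of the vectors $Y_1\cdots Y_kv$ with $Y_1,\dots,Y_k\in\fr u$ and $v\in V$.

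\begin{theorem}\label{T:closed}
For every parabolic subalgebra $\fr q$ of $\fr g$ and every $k\geq1$, the subspace $\fr u^kV$ is closed in $V$. If $\fr q$ is special, then $V_K\cap\fr u^kV=\fr u^kV_K$ and
\[
V/\fr u^kV\cong\prod_n\bigl((V_K/\fr u^kV_K)[n]\bigr)_\infty .
\]
If $\fr q$ has a stable Levi factor, then $V/\fr u^kV\cong(V_K/\fr u^kV_K)_\infty$.
\end{theorem}

\begin{proof}
Let $F=\cU(\fr u)/\fr u^k\cU(\fr u)$, with $\fr u$ acting by left multiplication and a Levi subgroup acting by conjugation. This is a finite-dimensional algebraic representation of the parabolic subgroup. For every $\fr u$-module $E$, the map $v\mapsto[1\otimes v]$ induces a bijection $E/\fr u^kE\to H_0(\fr u,F\otimes E)$. So $\fr u^kV$ is the kernel of a continuous surjection $V\to H_0(\fr u,F\otimes V)$. The target is a Fr\'echet space by Theorem \ref{T:main}(i). Hence $\fr u^kV$ is closed, and $V/\fr u^kV$ is topologically isomorphic to the target. The remaining statements are Theorem \ref{T:main}(ii) and (iii) with $j=0$.
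\end{proof}

\end{document}
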